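\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\area{\operatorname{area}}
\def\dens{\operatorname{dens}}
\def\dist{\operatorname{dist}}
\def\rad{\operatorname{rad}}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\J{\mathcal J}
\def\I{\mathcal I}
\def\N{\mathcal N}

\begin{document}
\title[Typical orbits of entire functions]{Typical orbits of entire functions\\ with finitely many singular values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an entire function with finitely many singular values. Suppose that $f$ has no irrationally indifferent cycles and that its repelling multipliers stay away from the unit circle. We show that either almost every orbit is dense, or almost every point of the Julia set escapes or has as its limit set a union of closures of singular orbits. In particular, $f$ has only finitely many attractors. Nothing is assumed about the growth of $f$ or about the singular orbits. If $f$ is transcendental and has bounded criticality, then the non-escaping part of the Julia set consists of finitely many ergodic components. The description of limit sets is deduced from a theorem that holds for all rational and meromorphic functions with finitely many singular values, with no condition on multipliers.
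\end{abstract}

\maketitle

\section{Introduction and main results}

Let $f$ be a non-affine entire function, with Julia set $\J(f)$ and escaping set $\I(f)$. For $x\in\C$ let $O(x)=\{f^n(x):n\geq0\}$, and let $\omega(x)$ be the set of finite limits of subsequences of $(f^n(x))$. Thus $x\in\I(f)$ if and only if $\omega(x)=\emptyset$. We are concerned with the question of what $\omega(x)$ is for Lebesgue almost every $x$.

Much is known about the area of $\I(f)$. It is positive in the sine family \cite{McM87} and under the growth condition of Aspenberg and Bergweiler \cite{AB12}. It is zero under the conditions of Eremenko and Lyubich \cite{EL92} and of Cui \cite{Cui16}. To pass from $\area\I(f)=0$ to $\area\J(f)=0$, Cui assumes that $f$ is of disjoint type. In general $\J(f)\setminus\I(f)$ can have positive area, as happens for $e^z$ and for some quadratic polynomials \cite{BC12,AL22}. It is this set that we study.

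Let $S=S(f)$ be the set of finite singular values of $f$. We say that $f$ is of \emph{ergodic type} if $\J(f)=\C$, almost every orbit is dense, and every completely invariant measurable set has zero or full measure. Bock \cite{Boc96}, extending a theorem of Lyubich \cite{Lyu83}, showed that if $f$ is not of ergodic type, then
\begin{equation}\label{bock}
\omega(x)\subset\overline{\bigcup_{v\in S}O(v)}\qquad\text{for almost every }x\in\J(f).
\end{equation}
For rational maps only the recurrent critical points are needed here \cite{BMO99}. However, \eqref{bock} does not say which subsets occur, or whether finitely many do, or even whether a typical non-escaping orbit approaches a singular value. Lyubich \cite{Lyu87} and Rees \cite{Ree86} proved that $\omega(x)=O(0)$ almost everywhere for $e^z$. Results of this kind were later obtained for special families with restricted singular orbits; see \cite{Hem05,CJK24}.

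We determine the typical limit sets for all entire functions with finite $S$ that satisfy the following condition:
\begin{equation}\label{gap}
\begin{gathered}
f\text{ has no irrationally indifferent cycle, and}\\
\inf\{|\lambda|:\lambda\text{ is the multiplier of a repelling cycle}\}>1.
\end{gathered}
\end{equation}
The multipliers need not grow with the period, and parabolic cycles are allowed. The function may have infinite order, asymptotic values, and recurrent or unbounded singular orbits.

The basic statement concerns individual points. A point of $\J(f)$ is \emph{radial} if a fixed disk can be pulled back univalently along arbitrarily long pieces of its orbit; see Section 2.

\begin{theorem}\label{pointwise}
Let $f$ be a non-affine entire function with finite $S$ which satisfies \eqref{gap}. If $x\in\J(f)$ is neither radial nor eventually mapped to a parabolic cycle, then
\begin{equation}\label{formula}
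\omega(x)=\bigcup_{v\in S\cap\omega(x)}\overline{O(v)}.
\end{equation}
\end{theorem}

\begin{theorem}\label{attractors}
Let $f$ be as in Theorem \ref{pointwise}. Then $f$ is of ergodic type, or \eqref{formula} holds for almost every $x\in\J(f)$. In both cases there is a finite list of closed sets such that $\omega(x)$ is on this list for almost every $x\in\C$.
\end{theorem}

In this sense $f$ has finitely many attractors, and their basins together with $\I(f)$ cover almost all of the plane; compare \cite{Mil85}.

We say that $f$ has \emph{bounded criticality} if $\J(f)$ contains no asymptotic value and the local degree of $f$ is bounded on $\J(f)$. This holds for all maps $ae^z+be^{-z}$ with $ab\neq0$. A point $v$ is \emph{recurrent} if $v\in\omega(v)$.

\begin{theorem}\label{ergodic}
Let $f$ be as in Theorem \ref{pointwise}. Suppose that $f$ is transcendental, has bounded criticality, and is not of ergodic type.
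\begin{itemize}
\item[(a)] For almost every $x\in\J(f)\setminus\I(f)$, the set $\omega(x)$ is a union of limit sets of recurrent singular values, not all of which are periodic.
\item[(b)] Up to a null set, $\J(f)\setminus\I(f)$ is a finite union of completely invariant sets on each of which $f$ is ergodic.
\end{itemize}
\end{theorem}

Bounded criticality cannot be omitted. A cycle $(z_j)$ of $e^z$ has $|\lambda|=\prod|\im z_j/\sin(\im z_j)|$ and contains a point with $|\im z_j|\geq\pi/3$, so \eqref{gap} holds. But both conclusions fail for $e^z$ by \cite{Lyu87}. Finiteness of the number of ergodic components is known for certain unicritical polynomials \cite{Pra98} and for non-renormalizable box mappings \cite{CDKS22}. Those proofs use puzzle partitions, which we do not have.

Theorem \ref{pointwise} follows from two results that do not assume \eqref{gap}. Call a disk $D(z_0,r)$ \emph{$\kappa$-trivial} if there is $p\geq1$ with
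\[
|f^p(z)-z|\leq\kappa r\qquad\text{for all }z\in D(z_0,r).
\]
Let $\N(f)$ be the set of $y\in\C$ such that every neighborhood of $y$ contains a $\kappa$-trivial disk for every $\kappa>0$. For example, $\N(f)$ contains all Siegel disks.

\begin{theorem}\label{general}
Let $f$ be a transcendental meromorphic function with finite $S$, or a rational map of degree at least two with $f(\infty)=\infty$. If $x\in\J(f)$ is not radial and its orbit does not contain $\infty$, then
\[
\omega(x)\subset\N(f)\cup\bigcup_{v\in S\cap\omega(x)}\overline{O(v)}.
\]
\end{theorem}

\begin{theorem}\label{closing}
Let $f$ be a non-affine entire function with finite $S$. For every $\varepsilon>0$ there is $\kappa>0$ with the following property. If $D$ is a $\kappa$-trivial disk, then there are $q\geq1$ and a connected set $\Gamma$ which meets $D$, contains a fixed point of $f^q$, and satisfies $|(f^q)'-1|\leq\varepsilon$ on $\Gamma$.
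\end{theorem}

We do not know whether \eqref{gap} can be dropped from Theorems \ref{attractors} and \ref{ergodic}, or whether the number of ergodic components is at most $\#S$.

The main idea is as follows. When a disk is pulled back along an orbit, we slit it each time it meets a singular value $v$. The resulting loss of conformal radius is bounded by the increase of the hyperbolic metric \emph{at $v$} caused by removing the current orbit point. These increases telescope, so the total loss is small however long the orbit is.

Removing more and more repelling cycles, so that finitely many singular values have little effect, is a device of Ye \cite{Ye26}. He used it to discard finitely many singular orbits from statements about wandering and Baker domains. Lim \cite{Lim26} applied it to subsets of the Julia set on which $f$ is injective. Our induction on the length of a pullback resembles the proofs of Ma\~n\'e's theorem in \cite{ST00,RvS11}, where the relevant singular values must be non-recurrent.

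\medskip
\noindent{\bf\textit{Structure of the article.}} Section 2 collects auxiliary results, and Section 3 contains the proof of Theorem \ref{general}. In Section 4 we prove Theorem \ref{closing} and deduce Theorems \ref{pointwise} and \ref{attractors}. Theorem \ref{ergodic} is proved in Section 5.

\section{Preliminaries}

Throughout, $f$ is as in Theorem \ref{general} and $s=\#S$. We write $x_n=f^n(x)$. Orbits and closures are taken in $\C$.

\subsection{Notation and dynamical facts}
For a disk $B$, we denote by $cB$ the concentric disk with $c$ times the radius, and we put $\dens(A,B)=\area(A\cap B)/\area B$. A set $P\subset\C$ is \emph{forward invariant} if $f(P)\cap\C\subset P$. We use Koebe's distortion and one quarter theorems freely.

A point $x\in\J(f)$ is \emph{radial} if there are $m\geq0$, a disk $D(y,r)$ and $n_k\to\infty$ such that $x_{n_k}\to y$ and there is a branch of $f^{-(n_k-m)}$ on $D(y,r)$ taking $x_{n_k}$ to $x_m$.

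The Julia set is perfect and repelling periodic points are dense in it \cite{Ber93}. Hence
\begin{equation}\label{unbounded}
\text{no subsequence of }(f^n)\text{ is bounded near a point of }\J(f).
\end{equation}
If $f$ is entire, then it has finitely many non-repelling cycles. If $f$ is also transcendental, then every iterate $F$ of $f$ satisfies
\begin{equation}\label{EL}
|zF'(z)/F(z)|\to\infty\qquad\text{as }F(z)\to\infty.
\end{equation}
For both facts see \cite{EL92}. We denote the set of parabolic periodic points by $\Pi$.

\begin{lemma}\label{exit}
If $x\in\J(f)$ is not preperiodic, then no repelling or parabolic periodic point is an isolated point of $\omega(x)$.
\end{lemma}

\begin{proof}
Let $\zeta\in\omega(x)$ be such a point, of period $p$, and let $\eta$ be small. Every point of $\J(f)\cap D(\zeta,\eta)$ other than $\zeta$ leaves this disk under iteration of $f^p$. In the parabolic case this is the flower theorem. So $\omega(x)$ meets $\{\eta\leq|z-\zeta|\leq C\eta\}$, with $C$ independent of $\eta$.
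\end{proof}

The next lemma is the usual argument for \eqref{bock}.

\begin{lemma}\label{type}
Let $f$ be entire and let $E\subset\J(f)$ be forward invariant and of positive area. Suppose that every forward invariant $A\subset E$ of positive area has full measure in some disk. Then $f$ is of ergodic type. This applies to the set of radial points if it has positive area.
\end{lemma}

\begin{proof}
Such a disk meets $\J(f)$, so its iterates cover $\C$ with at most one exception. Hence every such $A$, including $E$ itself, has full measure in $\C$. It follows that $\J(f)=\C$ and that all forward invariant measurable sets have zero or full measure. In particular, the points whose orbits avoid a given disk form a null set.

Now let $A$ consist of radial points. Choose $x\in A$ such that all $x_n$ are density points of $A$. By \eqref{unbounded} and Koebe's theorem, the pullbacks of $D(y,r/2)$ shrink to $x_m$ with bounded distortion. Thus $A$ has full measure in $D(y,r/2)$.
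\end{proof}

\subsection{The hyperbolic metric}
Let $X\subset\C$ be open and omit at least two points. We write $\rho_X$ and $d_X$ for the hyperbolic density and distance of curvature $-1$, with $d_X=\infty$ between different components. Schwarz's lemma, applied to a universal covering, gives
\begin{equation}\label{coth}
\frac{\rho_{X\setminus Q}(v)}{\rho_X(v)}\leq\coth\frac L2\qquad\text{if }Q\subset X\text{ is finite and }d_X(v,Q)\geq L.
\end{equation}
The conformal radius of a simply connected domain $W$ at $z$ is denoted by $\rad(W,z)$.

\begin{lemma}\label{slit}
Let $W\subset X$ be simply connected and let $z,v\in W$ be distinct. There is a simply connected domain $W'$ with $z\in W'\subset W\setminus\{v\}$ and
\[
\log\frac{\rad(W,z)}{\rad(W',z)}\leq2\log\frac{\rho_{X\setminus\{z\}}(v)}{\rho_X(v)}.
\]
\end{lemma}

\begin{proof}
Map $W$ conformally onto $\D$ with $z\mapsto0$ and $v\mapsto t=e^{-g}$, and remove $[t,1)$. This divides the conformal radius by $(1+t)^2/(4t)=\cosh^2(g/2)$.

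Since $d_X\leq d_W$, there is a universal covering $\pi$ of a component of $X$ with $\pi(0)=v$ and $\pi(e^{-g'})=z$, where $g'\geq g$. Therefore
\[
\frac{\rho_{X\setminus\{z\}}(v)}{\rho_X(v)}=\frac{\rho_{\D\setminus\pi^{-1}(z)}(0)}{\rho_\D(0)}\geq\frac{\rho_{\D\setminus\{e^{-g'}\}}(0)}{\rho_\D(0)}=\frac{\sinh g'}{g'}\geq\cosh\frac g2.\qedhere
\]
\end{proof}

\begin{lemma}\label{far}
Let $P_1\subset P_2\subset\dots$ be closed sets with $\J(f)\cap\C\subset\overline{\bigcup P_k}$, and put $X_k=\C\setminus P_k$. Let $K\subset\J(f)$ be closed in $\C$ and let $v\notin K\cup\bigcup P_k$. Then $d_{X_k}(v,K\cap X_k)\to\infty$.
\end{lemma}

\begin{proof}
Otherwise there are holomorphic maps $\pi_k:\D\to X_k$ with $\pi_k(0)=v$ and $\pi_k(t_k)\in K$, where $\sup|t_k|<1$. By Montel's theorem a subsequence converges. The limit is non-constant and its image meets $\J(f)$, hence some $P_j$. This contradicts Hurwitz's theorem.
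\end{proof}

\subsection{Fatou coordinates}
We need a standard construction; compare \cite{Shi00}.

\begin{lemma}\label{fatou}
Suppose that the holomorphic maps $G_n$ converge to $w\mapsto w+1$ uniformly on compact subsets of $\C$, and let $A>0$. For large $n$ there are univalent maps $\psi_n$ on $D(0,A+1)$ with $\psi_n(0)=0$, $\psi_n\to\mathrm{id}$, and $G_n(\psi_n(w))=\psi_n(w+1)$ for $|w|<A$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, compactly supported and equal to $1$ on $[-A-3,A+3]$. For $0\leq\xi\leq1$ put $\Psi_n(\xi+iy)=\xi+iy+\xi\chi(y)(G_n(iy)-iy-1)$. Let $\theta_n$ be the quasiconformal map that fixes $0$, commutes with $w\mapsto w+1$, and has as its dilatation the periodic extension of that of $\Psi_n$. Then $\theta_n\to\mathrm{id}$. The map $\psi_n=\Psi_n\circ\theta_n^{-1}$ is conformal, and the functional equation extends it to $D(0,A+2)$, where it tends to the identity.
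\end{proof}

\section{Proof of Theorem \ref{general}}

In this section $P\subset\C$ is a closed forward invariant set with at least two points, and $X=\C\setminus P$. We call a point $z$ \emph{$L$-far} (with respect to $P$) if $z\in X$ and $d_X(z,v)\geq L$ for all $v\in S\cap X$. Theorem \ref{general} will follow from this quantitative version.

\begin{theorem}\label{pullback}
For every $\kappa>0$ there is $L=L(\kappa,s)$ with the following property. Let $U\subset\C$ be an open set containing no $\kappa$-trivial disk, and put $\delta(z)=\dist(z,P\cup\partial U)$. Suppose that $x\in\J(f)$, that $x_1,\dots,x_n$ are $L$-far, and that $x_n\in U$. Then there is a branch of $f^{-n}$ on $D(x_n,\delta(x_n)/64)$ taking $x_n$ to $x$.
\end{theorem}

We first treat orbits that return to the disk a bounded number of times.

\begin{lemma}\label{few}
Let $M\geq1$ and let $L$ satisfy
\begin{equation}\label{choiceL}
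2s(M+1)\log\coth(L/2)\leq\log2.
\end{equation}
Suppose that $x_1,\dots,x_n$ are $L$-far, that $B=D(x_n,r)\subset X$, and that $x_j\in B$ for at most $M$ indices $1\leq j<n$. Then there is a branch of $f^{-n}$ on $\frac18B$ taking $x_n$ to $x_0$.
\end{lemma}

\begin{proof}
We define simply connected domains $W_j\ni x_j$ which $f^{n-j}$ maps univalently into $B$. They lie in $X$ because $P$ is forward invariant. Put $W_n=B$. Given $W_j$ with $j\geq1$, remove the singular values from it one after another, using the slits in the proof of Lemma \ref{slit}. On the resulting domain $W_j^*$ there is a branch of $f^{-1}$ taking $x_j$ to $x_{j-1}$. Let $W_{j-1}$ be its image. Then
\begin{equation}\label{loss}
\log\frac{r}{\rad(f^n(W_0),x_n)}=\sum_{j=1}^n\ell_j,\qquad\text{where }\ \ell_j=\log\frac{\rad(W_j,x_j)}{\rad(W_j^*,x_j)}.
\end{equation}

If $1\leq i<j$ and $x_i\in W_j$, then $x_{i+n-j}\in B$. So for each $j$ there are at most $M$ such $i$. We can therefore color $1,\dots,n$ successively with $M+1$ colors, so that $x_i\notin W_j$ whenever $i<j$ have the same color.

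Let $j_1<\dots<j_p$ be the indices of one color, and put $Y_k=X\setminus\{x_{j_1},\dots,x_{j_k}\}$. Then $W_{j_k}\subset Y_{k-1}$. Lemma \ref{slit} and \eqref{coth} give
\[
\sum_{k=1}^p\ell_{j_k}\leq2\sum_{v\in S\cap X}\sum_{k=1}^p\log\frac{\rho_{Y_k}(v)}{\rho_{Y_{k-1}}(v)}=2\sum_{v\in S\cap X}\log\frac{\rho_{Y_p}(v)}{\rho_X(v)}\leq2s\log\coth\frac L2.
\]
Summing over the colors, we see that \eqref{loss} is at most $\log2$. By the one quarter theorem, $f^n(W_0)\supset\frac18B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pullback}]
Let $M=M(\kappa)$ be large, as specified below, and choose $L$ by \eqref{choiceL}. We use induction on $n$. Put $r=\delta(x_n)/4$ and $B=D(x_n,r)$, so that $2B\subset U\cap X$. We have to define the branch on $\frac1{16}B$.

If fewer than $M$ indices $1\leq j<n$ satisfy $x_j\in B$, then Lemma \ref{few} applies. Otherwise let $m_1>\dots>m_M$ be the last $M$ of them. Applying Lemma \ref{few} to $x_{m_M},\dots,x_n$, we obtain branches $\varphi_i$ of $f^{-(n-m_i)}$ on $\frac18B$ with $\varphi_i(x_n)=x_{m_i}$. We claim that
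\begin{equation}\label{contract}
|\varphi_i'(x_n)|<1/8\qquad\text{for some }i.
\end{equation}

First, $|\varphi_i'(x_n)|<64$ for all $i$. Otherwise $\varphi_i(\frac18B)\supset B$, so $f^{n-m_i}$ maps $B$ into itself, contrary to $x_n\in\J(f)$. Hence, if \eqref{contract} fails, the $M$ pairs $\big((x_{m_i}-x_n)/r,\varphi_i'(x_n)\big)$ lie in a fixed compact subset of $\C\times(\C\setminus\{0\})$. So there are $i<j$ with
\[
|x_{m_i}-x_{m_j}|\leq\epsilon_Mr,\qquad|\varphi_i'(x_n)/\varphi_j'(x_n)-1|\leq\epsilon_M,
\]
where $\epsilon_M\to0$ as $M\to\infty$. The iterate $F=f^{m_i-m_j}$ equals $\varphi_i\circ\varphi_j^{-1}$ on $D(x_{m_j},r/256)$ and is univalent there. For $\tau\leq1/512$, Koebe's theorem yields
\[
|F(z)-z|\leq(2\epsilon_M+C\tau^2)r\qquad\text{on }D(x_{m_j},\tau r),
\]
with an absolute constant $C$. Choose $\tau$ with $C\tau\leq\kappa/2$, and then $M$ with $4\epsilon_M\leq\kappa\tau$. Then this disk is $\kappa$-trivial and lies in $U$. This contradiction proves \eqref{contract}.

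For $i$ as in \eqref{contract}, Koebe's theorem gives $\varphi_i(\frac1{16}B)\subset D(x_{m_i},r/32)$. Since $x_{m_i}\in U$ and $\delta(x_{m_i})\geq3r$, the induction hypothesis provides a branch of $f^{-m_i}$ on this disk taking $x_{m_i}$ to $x$. Its composition with $\varphi_i$ is the required branch.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $P_0=\bigcup_{v\in S\cap\omega(x)}\overline{O(v)}$, and suppose that there is $y\in\omega(x)\setminus(P_0\cup\N(f))$. Choose $\kappa>0$ and a neighborhood $U$ of $y$ without $\kappa$-trivial disks, and let $L=L(\kappa,s)$. The finite set $S\setminus P_0$ does not meet $\omega(x)$. After replacing $x$ by an iterate, it does not meet $K=\overline{O(x)}$ either.

Let $P$ be the union of $P_0$ and finitely many repelling cycles avoiding $S\cup\{y\}$. The orbit of $x$ avoids $P$, since $y\in\omega(x)\setminus P$. By Lemma \ref{far} we can choose the cycles so that all $x_n$ are $L$-far. Now let $x_{n_k}\to y$. As $\delta(y)>0$, Theorem \ref{pullback} shows that $x$ is radial. This is a contradiction.
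\end{proof}

\section{Construction of a nearly indifferent cycle: proof of Theorems \ref{closing}, \ref{pointwise} and \ref{attractors}}

From now on $f$ is entire. In a $\kappa$-trivial disk, an iterate acts like a unit translation on a wide strip. We continue this strip backwards. Either it closes up and surrounds a fixed point, or it converges to one.

\begin{proof}[Proof of Theorem \ref{closing}]
Fix a large integer $R$, depending on $\varepsilon$ and $s$, and put $\varrho=10(s+1)R$. Terms $o(1)$ tend to $0$ as $\kappa\to0$ with $R$ fixed.

\smallskip
\emph{Step 1: coordinates.} Let $D=D(z_0,r)$ and $|f^p(z)-z|\leq\kappa r$ on $D$. Then $|(f^p)'-1|\leq2\kappa$ on $\frac12D$, so $f,f^2,\dots,f^p$ are univalent there. We may assume that $u_p=f^p(z_0)-z_0\neq0$, since otherwise $\Gamma=\{z_0\}$ will do. Choose $1\leq q\leq p$ minimizing $|f^q(z_0)-z_0|$, and put $F=f^q$ and $u=F(z_0)-z_0$. Since $|u|\leq|u_p|\leq\kappa r$, we have
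\[
F'(z_0)u_p(1+o(1))=F(f^p(z_0))-F(z_0)=f^p(F(z_0))-F(z_0)=u_p(1+o(1)).
\]
So $F'(z_0)=1+o(1)$, and we may also assume that $u\neq0$.

In the coordinate $z=z_0+uw$, the map $F$ is $w+1+o(1)$ on bounded sets. Lemma \ref{fatou} gives a univalent map $h(w)=z_0+u(w+o(1))$ with $h(0)=z_0$ and $F(h(w))=h(w+1)$ for $|w|<13\varrho$. By Koebe's theorem the maps $f^l\circ h$, $0\leq l\leq q$, have distortion $1+o(1)$. They also conjugate $w\mapsto w+1$ to $F$. Hence
\begin{equation}\label{flat}
F'(z)=1+o(1),\qquad\frac{dz}{F(z)-z}=(1+o(1))\,dw
\end{equation}
for $z=f^l(h(w))$, $|w|<12\varrho$ and $0\leq l\leq q$.

\smallskip
\emph{Step 2: closed curves.} Let $z_*\in D$ and $m\geq1$. Let $\gamma$ be a path from $z_*$ to $f^m(z_*)$, and $\sigma$ a path from $z_*$ to $F(z_*)$. With $g=\gcd(m,q)$, put
\begin{equation}\label{cycle}
Z=\sum_{0\leq l<q,\ g\mid l}f^l\circ\gamma\ -\sum_{0\leq l<m,\ g\mid l}f^l\circ\sigma.
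\end{equation}
This is a single closed curve through $z_*$, which visits the points $f^l(z_*)$ in the order given by adding $m$ modulo $m+q$. Suppose that $F(z)\neq z$ and $|F'-1|\leq\varepsilon$ on $Z$, and that
\begin{equation}\label{period}
\int_Z\frac{dz}{F(z)-z}\neq0.
\end{equation}
Then $F$ has a fixed point in a bounded component of $\C\setminus Z$. By the maximum principle, the union of $Z$ and this component can be taken as $\Gamma$.

As a first application, suppose that $f^j(h(w))=h(w')$ with $0<j<q$ and $|w|,|w'|<12\varrho$. Put $t=w'-w$. Since also $f^j(h(w+1))=h(w'+1)$, and $f^j\circ h$ has distortion $1+o(1)$, we get $f^j(z_0)=z_0+u(t+o(1))$. Likewise $f^{q-j}(z_0)=z_0+u(1-t+o(1))$. By the choice of $q$, both $|t|$ and $|1-t|$ are at least $1-o(1)$, so $\dist(t,[0,1])\geq1/2$. Take $m=j$, $\gamma=h([w,w'])$ and $\sigma=h([w,w+1])$. By \eqref{flat}, the integral \eqref{period} equals $(q/g)(t-j/q+o(1))\neq0$, and we are done. So we may assume that
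\begin{equation}\label{disjoint}
f^j\big(h(D(0,12\varrho))\big)\cap h(D(0,12\varrho))=\emptyset\qquad\text{for }0<j<q.
\end{equation}

\smallskip
\emph{Step 3: continuing the strips.} Put
\[
E=h(D(0,\varrho)),\qquad E^+=h(D(0,2\varrho)),\qquad m_0=3\varrho q,\qquad m_1=10\varrho q.
\]
For $a\in\{0,\dots,s\}$ and $0<b\leq R$ consider the rectangle
\[
T(b)=\{w:|\re w|<R,\ |\im w-2aR|<b\}\subset D(0,\varrho/2).
\]
Rectangles with different $a$ are disjoint. For each $a$, which we suppress in the notation, we construct a non-increasing sequence of numbers $b_m$ and univalent maps $h_m$. They satisfy $h_0=h$ and
\begin{equation}\label{relations}
f\circ h_{m+1}=h_m,\qquad F(h_m(w))=h_m(w+1),
\end{equation}
wherever both sides are defined.

For $0\leq m\leq m_1$, write $m=kq-j$ with $0\leq j<q$, and put $h_m(w)=f^j(h(w-k))$ and $b_m=R$. By \eqref{disjoint}, $h_m(T(R))$ misses $E^+$ unless $q\mid m$ and $m\leq m_0$. For $m>m_1$ we proceed inductively.
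\begin{itemize}
\item If $h_{m-1}(T(b_{m-1}))$ contains a singular value, we stop and say that the strip \emph{dies}.
\item Otherwise let $h_m$ be the lift of $h_{m-1}$ under $f$ on $T(b_{m-1})$ for which $h_m(w+1)=h_{m-q}(w)$. If $h_m(T(b_{m-1}/2))$ meets $E^+$, we stop and say that the strip \emph{returns}.
\item If it does not return, let $b_m$ be the largest $b\leq b_{m-1}$ with $h_m(T(b))\cap E=\emptyset$.
\end{itemize}
Thus $h_m(T(b_m))$ misses $E$ unless $q\mid m$ and $m\leq m_0$. Applying $f^l$, we obtain the following for $m\geq l$, even if $h_m$ and $h_l$ belong to different strips:
\begin{equation}\label{overlap}
\begin{gathered}
\text{if }h_m(w)=h_l(w')\text{ and }w\in T(b_{m-l}),\\
\text{then }m-l=kq\leq m_0\text{ for an integer }k,\text{ and }w'=w-k.
\end{gathered}
\end{equation}
In particular, two strips cannot die at the same singular value. Since there are $s+1$ strips, one of them never dies. We fix this strip.

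\smallskip
\emph{Step 4: the strip stays wide.} We claim that $b_n\geq cR$ whenever $b_n$ is defined, where $c>0$ depends only on $s$. We take $R\geq4/c$ and use induction, so $b_{n-1}\geq4$. Put
\[
\sigma_l=h_l([0,1]+2aRi),\qquad\Sigma=\bigcup_{m_0<l\leq n}\sigma_l.
\]
Then $\Sigma\cap E^+=\emptyset$. Let $\Sigma_m$ be the union of those $\sigma_l$, $m_0<l\leq n$, with $l\equiv m\pmod q$ and $|l-m|\leq m_0$. Let $H_m(z)$ be the probability that Brownian motion started at $z$ first hits $\Sigma$ in $\Sigma_m$.

Call $m\leq n$ a \emph{cut} if $b_m<b_{m-1}$. Put two cuts in the same group if they are congruent modulo $q$ and have the same value of $\lfloor m/(Rq)\rfloor$. Consider a group with first cut $m$ and last cut $m'=m+kq$, where $0\leq k<R$. Put $b=b_{m-1}$ and $t=1-b_{m'}/b$. We show that
\begin{equation}\label{group}
t\leq1/2\qquad\text{and}\qquad H_m(z_0)\geq c_1t,
\end{equation}
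with an absolute constant $c_1>0$.

Let $b'$ be slightly larger than $b_{m'}$. There is $w\in T(b')$ with $h_{m'}(w)\in E$. We have $\re w\leq1-R$, because otherwise $h_{m'-q}(w-1)=h_{m'}(w)\in E$ with $w-1\in T(b_{m'-q})$. So $w^*=w+R$ satisfies $0<\re w^*\leq1$, and
\[
h_m(w^*)=F^{k+R}(h_{m'}(w))\in h(D(0,\varrho+2R))\subset h(D(0,3\varrho/2)).
\]
As the strip did not return at time $m$, we have $w^*\notin T(b/2)$. Letting $b'\to b_{m'}$ gives $t\leq1/2$.

Now take $b'\leq b(1-t/2)$, so that $w^*$ is at distance at least $tb/2$ from the horizontal sides of $T(b)$. Since $4\leq b\leq R$, Brownian motion from $w^*$ hits $[0,R-1]+2aRi$ before leaving $T(b)$ with probability at least $c_2t$, where $c_2>0$ is absolute. The map $h_m$ takes this segment into $\Sigma$, and $h_m(T(b))\cap\Sigma\subset\Sigma_m$ by \eqref{overlap}. Conformal invariance gives $H_m(h_m(w^*))\geq c_2t$. Harnack's inequality in $E^+$ now yields \eqref{group}.

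By \eqref{overlap}, the indices of the arcs $\sigma_l$ through a given point are congruent modulo $q$ and differ by at most $m_0$. So each point of $\Sigma$ belongs to $\Sigma_m$ for at most $12\varrho/R+2$ groups. Summing \eqref{group} over the groups, we get $\sum t\leq C(s)$. Therefore
\[
\log\frac R{b_n}\leq\sum\log\frac1{1-t}\leq2C(s),
\]
which proves the claim.

\smallskip
\emph{Step 5: conclusion.} Let $w\in T(b_{m-1}/2)$ with $0\leq\re w\leq2$, and suppose that $h_m$ is defined. Then $h_0,\dots,h_m$ are univalent on $D(w,cR/2)$. By \eqref{relations} and Koebe's theorem,
\begin{equation}\label{flat2}
F'(z)=1+O(1/R),\qquad\frac{dz}{F(z)-z}=(1+O(1/R))\,dw
\end{equation}
for $z=h_l(w)$ and $l\leq m$, with constants depending only on $s$.

Suppose that the strip returns at time $m$, say $h_m(w')=h(w)$ with $w'\in T(b_{m-1}/2)$ and $|w|<2\varrho$. Then $\re w'\leq1-R$, because $h_{m-q}(T(b_{m-1}/2))$ misses $E^+$. Applying $F^R$, we can add $R$ to both $w$ and $w'$. Now $0<\re w'\leq1$, $|w'-w|<3\varrho$ and $f^m(h(w))=h(w')$. Take $\gamma=h([w,w'])$ and $\sigma=h_m([w',w'+1])$ in \eqref{cycle}. By \eqref{flat} and \eqref{flat2}, we have $|F'-1|\leq\varepsilon$ on $Z$, and the integral \eqref{period} equals
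\[
\frac qg\,(w'-w+o(1))-\frac mg\,(1+O(1/R)).
\]
This is not zero since $m>10\varrho q$, so Step 2 applies.

Suppose finally that the strip never returns. The curve $\Gamma_0=\bigcup_{k\geq0}\sigma_{kq}$ meets $D$, and $|F'-1|\leq\varepsilon$ on it. It contains the points $\zeta_k=h_{kq}(2aRi)$, which satisfy $F(\zeta_k)=\zeta_{k-1}$. By \eqref{flat2} and the one quarter theorem, for large $R$ the domain $h_{kq}(T(cR))$ contains
\[
D_k=D(\zeta_k,2|F(\zeta_k)-\zeta_k|).
\]
By \eqref{overlap}, no point lies in infinitely many $D_k$. So every finite accumulation point $\zeta$ of $(\zeta_k)$ is fixed by $F$, and then $\Gamma=\Gamma_0\cup\{\zeta\}$ will do.

It remains to exclude that $\zeta_k\to\infty$. For a polynomial this would give $F'(\zeta_k)\to\infty$. In the transcendental case \eqref{EL} would give $F(\zeta_k)/\zeta_k\to0$, so that $0\in D_k$ for all large $k$. Both are impossible.
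\end{proof}

\begin{lemma}\label{parabolic}
Suppose that $f$ satisfies \eqref{gap}. For every $\eta>0$ there is $\kappa>0$ such that every $\kappa$-trivial disk meets the $\eta$-neighborhood of $\Pi$. In particular, $\N(f)\subset\Pi$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be given by Theorem \ref{closing}, and let $\zeta\in\Gamma$ be fixed by $F=f^q$. By \eqref{gap} and the finiteness of the number of non-repelling cycles, we have $\zeta\in\Pi$ and $F'(\zeta)=1$ if $\varepsilon$ is small. Assume that $\zeta=0$. Then $F=G^k$, where $G(z)=z+\alpha z^{\nu+1}+\dots$, $\alpha\neq0$, is the first iterate of $f$ that fixes $0$ with derivative $1$.

On the circle $|z|^\nu=\tau/k$ we have $G^j(z)=z(1+O(\tau))$ for $j\leq k$. Hence
\[
F'(z)=1+(\nu+1)\alpha kz^\nu(1+o(1))\qquad\text{as }\tau\to0,
\]
uniformly in $k$. Fix $\tau<\eta^\nu$ so small that $|F'-1|\geq|\alpha|\tau$ on this circle. If $\varepsilon<|\alpha|\tau$, then $\Gamma$ does not meet the circle, so $\Gamma\subset D(\zeta,\eta)$. As $\Pi$ is finite, one $\varepsilon$ works for all $\zeta$.
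\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}]
Let $P_0$ be the right side of \eqref{formula}. Since $\omega(x)$ is closed and forward invariant, $P_0\subset\omega(x)$. By Theorem \ref{general} and Lemma \ref{parabolic}, $\omega(x)\subset P_0\cup\Pi$. A point of $\omega(x)\setminus P_0$ would thus be parabolic and isolated in $\omega(x)$. Preimages of repelling cycles are radial, so $x$ is not preperiodic. Lemma \ref{exit} shows that there is no such point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{attractors}]
If $f$ is not of ergodic type, the radial points form a null set by Lemma \ref{type}. So \eqref{formula} holds almost everywhere on $\J(f)$, which leaves at most $2^s$ possibilities for $\omega(x)$. There are no wandering or Baker domains \cite{EL92,Ber93}, and no Siegel disks by \eqref{gap}. Hence every non-escaping orbit in the Fatou set converges to one of finitely many cycles.
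\end{proof}

\section{Ergodic components: proof of Theorem \ref{ergodic}}

Let $f$ be as in Theorem \ref{ergodic}. Choose $r_0>0$ such that for each $v\in S\setminus\Pi$ the disk $\overline{D(v,r_0)}$ contains no other point of $S\cup\Pi$. The preimages of these disks have distance at least $2\eta$ from $\Pi$, for some $\eta>0$. By Lemma \ref{parabolic}, there is $\kappa>0$ such that $U=\{z:\dist(z,\Pi)>\eta\}$ contains no $\kappa$-trivial disk. Here $U=\C$ if $\Pi=\emptyset$. Let $L=L(\kappa,s)$ be given by Theorem \ref{pullback}.

\begin{lemma}\label{transfer}
There is $0<\beta<1$, depending only on $f$, with the following property. Let $x\in\J(f)$ be a density point of a forward invariant measurable set $A$. Let $P_k\supset\Pi$ be closed forward invariant sets, let $n_k\to\infty$, and let $B_k$ be disks centered at $x_{n_k}$. Suppose that for every $k$:
\begin{itemize}
\item[(i)] $x_1,\dots,x_{n_k-1}$ are $L$-far with respect to $P_k$;
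\item[(ii)] $B_k\cap f(P_k)=\emptyset$, and $B_k\subset D(v,r_0)$ for some $v\in(S\cap\J(f))\setminus\Pi$.
\end{itemize}
Then $\dens(A,\beta B_k)\to1$.
\end{lemma}

\begin{proof}
Write $n=n_k$ and $B_k=D(x_n,r)$. Let $W$ be the component of $f^{-1}(B_k)$ containing $x_{n-1}$. By bounded criticality, $W$ is simply connected and $f:W\to B_k$ is proper of degree at most some $d=d(f)$. Let $\psi:\D\to W$ be conformal with $\psi(0)=x_{n-1}$. Then $b=(f\circ\psi-x_n)/r$ is a Blaschke product of degree at most $d$ with $b(0)=0$.

Since $W$ misses $P_k$ and $\dist(x_{n-1},\Pi)\geq2\eta$, we have
\[
|\psi'(0)|\leq4\dist(x_{n-1},P_k)\leq8\dist(x_{n-1},P_k\cup\partial U).
\]
By Theorem \ref{pullback} and Koebe's theorem, there is an absolute constant $\tau>0$ such that the branch $\varphi$ of $f^{-(n-1)}$ taking $x_{n-1}$ to $x$ is defined on $\psi(D(0,2\tau))$. By \eqref{unbounded}, $(\varphi\circ\psi)'(0)\to0$ as $k\to\infty$. Since $x$ is a density point, $(\varphi\circ\psi)^{-1}(A)$ has density tending to $1$ in $D(0,\tau)$.

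Blaschke products of degree at most $d$ that fix $0$ have no constant limits. So $b(D(0,\tau))\supset D(0,\beta)$ with $\beta=\beta(d)>0$. Moreover, $b'$ is uniformly bounded on $D(0,\tau)$. As $f^n(A)\subset A$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
(a) Let $E$ be the forward invariant set of all $x\in\J(f)$ for which some $v\in S\cap\omega(x)$ is not in $\overline{f(\omega(x))}$. We show that $E$ is a null set.

Let $A\subset E$ be forward invariant and of positive area. Take $x\in A$ such that all $x_n$ are density points of $A$, and let $v$ be as in the definition of $E$. Note that $v$ is not periodic. Passing to an iterate, we may assume that $\overline{O(x)}$ misses $S\setminus\omega(x)$. Let $P$ be the union of $\omega(x)$, $\Pi$ and finitely many repelling cycles avoiding $S$. Then $v\notin\overline{f(P)}$, so the orbit of $x$ avoids $P$. By Lemma \ref{far} we can arrange that all $x_n$ are $L$-far.

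Apply Lemma \ref{transfer} with $P_k=P$, with $x_{n_k}\to v$, and with disks of a fixed small radius. It shows that $A$ has full measure near $v$. As $f$ is not of ergodic type, Lemma \ref{type} implies that $E$ is null.

Thus almost every $x\in\J(f)\setminus\I(f)$ satisfies \eqref{formula}, lies outside $E$, and is not preperiodic. For such $x$ and $v,v'\in S\cap\omega(x)$, write $v'\to v$ if $v\in\overline{O(f(v'))}$. This relation is transitive, and every $v$ has a predecessor because $x\notin E$. Since $S$ is finite, every $v$ has a predecessor $v'$ with $v'\to v'$. Such a $v'$ is recurrent and $\overline{O(v')}=\omega(v')$. So $\omega(x)$ is the union of these sets $\omega(v')$. It is non-empty, and by Lemma \ref{exit} it is not a finite union of cycles. This proves (a).

\smallskip
(b) Let $M^n(R,f)$ denote the $n$-th iterate of the maximum modulus, and for large $R$ consider the closed forward invariant set
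\[
A_R=\{z:|f^n(z)|\geq M^n(R,f)\text{ for all }n\geq0\}\subset\I(f).
\]
Rippon and Stallard \cite{RS12} showed that $A_R$ is non-empty and that all its components are unbounded. The components of $\C\setminus f^{-k}(A_R)$ are therefore simply connected. Indeed, if a Jordan curve in one of them surrounded a point of $f^{-k}(A_R)$, then its image under $f^k$ would separate a component of $A_R$ from $\infty$.

Put $P_k=\Pi\cup f^{-k}(A_R)$ and $X_k=\C\setminus P_k$. These sets satisfy the hypothesis of Lemma \ref{far}. For large $k$ the set $S_1=S\cap X_k$ is independent of $k$, and it contains all non-periodic recurrent singular values. For $v\in S_1\cap\J(f)$ put $r_k(v)=\dist(v,f^{-k}(A_R))$. Then $r_k(v)\to0$.

Let $A\subset\J(f)\setminus\I(f)$ be forward invariant and of positive area. Choose a density point $x\in A$ that satisfies the conclusion of (a) and whose orbit avoids $S\cup\Pi$. The orbit lies in every $X_k$ and accumulates at a point of $S_1$. So there is a first time $n_k\geq1$ such that
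\[
d_{X_k}(x_{n_k},v_k)<L\qquad\text{for some }v_k\in S_1.
\]
By Lemma \ref{far}, $n_k\to\infty$, and $v_k\in\J(f)$ for large $k$.

The distance from $x_{n_k}$ to $v_k$ is also less than $L$ in the simply connected component of $\C\setminus f^{-k}(A_R)$ containing them. By Koebe's theorem there is $C=C(L)\geq1$ such that this component contains
\[
B_k=D(x_{n_k},r_k(v_k)/C),\qquad\text{and}\qquad B_k\subset D(v_k,Cr_k(v_k)).
\]
Lemma \ref{transfer} applies to these disks. Hence for \emph{every} large $k$ there is $v\in S_1\cap\J(f)$ with
\[
\dens\big(A,D(v,Cr_k(v))\big)\geq\frac{\beta^2}{2C^4}.
\]
The disks $D(v,Cr_k(v))$ do not depend on $A$. So $\J(f)\setminus\I(f)$ contains at most $2sC^4/\beta^2$ pairwise disjoint forward invariant sets of positive area. A family of disjoint completely invariant subsets of positive area with the largest possible number of members is the required decomposition.
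\end{proof}

\end{document}
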